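\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Large Deviations for the Front of the\\ Stochastic Fisher-KPP Equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the front of the Fisher-KPP equation with Wright-Fisher noise has a long-time large deviation rate function, and we find its small noise asymptotics at every velocity. In particular, we prove the prediction of Meerson and Sasorov that the cost of a slow front is the action of a travelling wave, and we obtain the exact order of the correction studied by Derrida and Shi for fast fronts.
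\end{abstract}

\section{Introduction}

Stochastic partial differential equations (SPDE) with a square root in the noise coefficient describe large populations spread over space. Super-Brownian motion, the Fleming-Viot process and the stepping stone model are the standard examples; see Etheridge \cite{Eth} and Shiga \cite{Sh1}. When one of two types in the stepping stone model has a selective advantage, its frequency solves the stochastic Fisher-KPP equation
\begin{equation}\label{spde}
\partial_tu=\partial_x^2u+u(1-u)+\sqrt{\ep\,u(1-u)}\,\dot W,
\end{equation}
where $\ep$ is inversely proportional to the population density. The advantageous type invades as a front, whose speed is $2$ when $\ep=0$.

Large deviation theory asks how unlikely it is for the front to keep up another speed for a long time. If $R_t$ is its position, one looks for a function $I_\ep$ such that
\[
\PP(R_t\approx vt)\approx\exp\left(-tI_\ep(v)\right),\qquad t\to\infty,
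\]
and then for the behavior of $I_\ep$ as $\ep\to0$. General background can be found in Dembo and Zeitouni \cite{DZ}.

On a bounded time interval, small noise large deviations for such models have a long history. Super-Brownian motion was treated by Fleischmann, G\"artner and Kaj \cite{FGK} and Xiang \cite{Xia}, and the Fleming-Viot process by Dawson and Feng \cite{DF}. Fatheddin and Xiong \cite{FX} approached both through one SPDE with non-Lipschitz coefficients. The rate in these works is an action functional, which for (\ref{spde}) reads
\begin{equation}\label{action}
\frac1{2\ep}\iint\frac{\left(\partial_tu-\partial_x^2u-u(1-u)\right)^2}{u(1-u)}\,dx\,dt .
\end{equation}
Results of this kind do not determine $I_\ep$, in which time tends to infinity first. The functional (\ref{action}) is not convex, so the cheapest history need not be stationary in a moving frame. It also vanishes on the travelling waves of all speeds $v\ge2$.

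The typical motion of the front has been studied extensively. Mueller and Sowers \cite{MS} proved that it has a speed. Mueller, Mytnik and Quastel \cite{MMQ} proved the conjecture of Brunet and Derrida \cite{BD} that this speed is about $2-\pi^2|\log\ep|^{-2}$. For branching Brownian motion with absorption or selection, the fluctuations on the time scale $|\log\ep|^3$ were described by Berestycki, Berestycki and Schweinsberg \cite{BBS} and Maillard \cite{Mai}.

What is known about $I_\ep$ comes from physics. For $v<2$, Meerson and Sasorov \cite{MeS} computed it by a WKB argument, assuming that the optimal history is a travelling wave. This assumption was checked numerically in \cite{MSV}. Near the typical speed, Brunet, Derrida, Mueller and Munier \cite{BDMM} predicted the cumulants of the position from a phenomenological model. For $v>2$, Derrida and Shi \cite{DS} studied a lattice version and obtained one-sided bounds, in which the effect of the noise is a power of $\ep$ depending on $v$.

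In this paper we prove that $I_\ep$ exists and determine it asymptotically over the whole range of velocities, with no gap between the three regimes. For slow fronts the main step is an explicit Lyapunov functional, which shows that no time-dependent strategy does better than a travelling wave. It rests on the elementary inequality used by Modica and Mortola \cite{MM} for phase transitions. For fast fronts we prove matching upper and lower bounds. Near the typical speed we use a Harnack inequality for the front. A superadditivity property in the population size then joins this window to the slow regime.

\section{Notations and Main Results}

Put $f(u)=u(1-u)$ and $N=2/\ep$. Let $P_t$ and $p_t$ be the semigroup and the kernel of $\partial_x^2$, and write $\ip gh=\int gh\,dx$. In (\ref{spde}), $W$ is a space-time white noise on a filtered space $(\Omega,\cF,\cF_t,\PP)$.

We use the following results of Shiga \cite{Sh1,Sh2}. For each measurable $u_0:\R\to[0,1]$, equation (\ref{spde}) has a $[0,1]$-valued mild solution. It is unique in law, and locally H\"older continuous for $t>0$. Let $(x_i(t))$ be a finite system of particles which move with generator $\partial_x^2$, split in two at rate $1$, and coalesce pairwise at rate $\ep\,\delta(x_i-x_j)dt$. Then
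\begin{equation}\label{shiga}
\E\prod_i\big(1-u_t(x_i(0))\big)=\E\prod_i\big(1-u_0(x_i(t))\big).
\end{equation}

Unless otherwise stated, $u_0=1_{(-\infty,0]}$. The individuals of the advantageous type are modelled by a Poisson process with intensity $Nu_t(x)dx$, and $R_t$ is the rightmost of them. Thus
\[
F_t(x):=\PP(R_t\le x)=\E\exp\Big(-N\int_x^\infty u_t(y)dy\Big).
\]
By (\ref{shiga}) and a reflection, this is also the law of the rightmost particle when the particle system starts from its Poisson equilibrium of intensity $N$ on $(-\infty,0]$. That system is the reaction $\mathsf A\rightleftharpoons2\mathsf A$ of \cite{DMS,MeS}.

\begin{theorem}\label{T1}
For every $\ep>0$ and $v\in\R$, the limits
\[
I^-_\ep(v)=-\lim_{t\to\infty}\frac1t\log\PP(R_t\le vt),\qquad
I^+_\ep(v)=-\lim_{t\to\infty}\frac1t\log\PP(R_t>vt)
\]
exist. They are finite and convex in $v$, and $I_\ep^-(v)$ is superadditive as a function of $N$.
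\end{theorem}

At each $v$ at most one of the two limits is nonzero. The rate function is $I_\ep=I_\ep^-+I_\ep^+$.

We begin with slow fronts. Let $\mathcal U$ be the set of $C^2$ functions $U:\R\to(0,1)$ for which $U-1_{(-\infty,0]}$, $U'$ and $U''$ are integrable. Let $\mathcal V$ be the set of smooth functions $\varphi:[0,1]\to(0,1)$ with $\varphi'<0$. Define
\[
\mathcal A_v(U)=\int_\R\frac{(U''+vU'+f(U))^2}{4f(U)}dx,\qquad
\mathcal B_v(\varphi)=\int_0^1\Big(2\sqrt{|\varphi'(y)|f(y)f(\varphi(y))}-v\varphi(y)\Big)dy,
\]
and $I_0(v)=\inf_{\mathcal U}\mathcal A_v$. Note that $N\mathcal A_v(U)$ is the action (\ref{action}) per unit time of the wave $U(x-vt)$.

\begin{theorem}\label{T2}
For all $v$ and $\ep$ we have $I^-_\ep(v)\le NI_0(v)$, and
\[
\lim_{\ep\to0}N^{-1}I_\ep^-(v)=I_0(v)=\sup_{\varphi\in\mathcal V}\mathcal B_v(\varphi).
\]
The infimum defining $I_0(v)$ is attained, and it is positive exactly when $v<2$. Moreover $I_0(0)=1/3$ and $I_0(-v)=I_0(v)+v$.
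\end{theorem}

For fast fronts the leading term does not depend on the noise, and we identify the order of the next one.

\begin{theorem}\label{T3}
For each $v>2$, as $\ep\to0$,
\[
I_\ep(v)=\frac{v^2}4-1+\ep^{\min\{1,\;v^2/4-1\}+o(1)}.
\]
\end{theorem}

It remains to describe the passage from one regime to the other. Let $w$ be the critical wave, that is, the decreasing solution of $w''+2w'+f(w)=0$ which joins $1$ to $0$. We fix its translate, and with it a constant $A>0$, by requiring that $e^xw(x)-Ax\to0$ as $x\to\infty$. For small $\ep$ define a large number $L$, a time $\tau$ and a speed $c$ by
\begin{equation}\label{L}
e^L=A^2N\tau,\qquad \tau=\frac{L^3}{2\pi^2},\qquad c=2\sqrt{1-\pi^2/L^2}.
\end{equation}
Thus $L=\log N+3\log\log N+O(1)$. With $\gamma$ denoting Euler's constant, put for $\mathrm{Re}\,\theta<1$
\begin{equation}\label{Lambda}
\Lambda(\theta)=-\theta\,\frac{\Gamma'(1-\theta)}{\Gamma(1-\theta)}
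=\gamma\theta+\int_0^\infty(e^{\theta y}-1-\theta y)\frac{e^y\,dy}{(e^y-1)^2},
\end{equation}
and let $J(x)=\sup_{\theta<1}(\theta x-\Lambda(\theta))$, which is finite for all real $x$.

\begin{theorem}\label{T4}
Let $v=v(\ep)$ be bounded. Then, as $\ep\to0$,
\[
I_\ep(v)=\begin{cases}
(1+o(1))\,NI_0(v)&\text{if }\ \tau(v-c)\to-\infty,\\[2pt]
(J(x)+o(1))/\tau&\text{if }\ \tau(v-c)\to x\in\R,\\[2pt]
(1+o(1))\,(v^2-c^2)/4&\text{if }\ \tau(v-c)\to+\infty.
\end{cases}
\]
Furthermore $I_0(v)\sim A^2\exp\big(-1-\pi/\sqrt{2-v}\,\big)$ as $v\uparrow2$.
\end{theorem}

Since $\Lambda(\theta)=\gamma\theta+\sum_{n\ge2}\zeta(n)\theta^n$, the middle line is the large deviation form of the prediction in \cite{BDMM}. The behavior of $I_0$ near $2$ was found formally in \cite{MeS,MSV}. Theorem \ref{T4} confines the zeros of $I_\ep$ to an interval of length $o(1/\tau)$; we do not prove that there is only one for fixed $\ep$.

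Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 3, 4 and 5, and Theorem \ref{T4} in Sections 6--8. The letter $K$ stands for positive constants which do not depend on $\ep$ or on time, and a subscript indicates further dependence. We write $\E_s$ for expectation given $\cF_s$, and $\cL Y$ for the drift per unit time of a semimartingale $Y$.

\section{Existence of the Rate Function}

The martingale part of $\ip{u_t}h$ has quadratic variation $\frac2N\int\ip{f(u_t)}{h^2}dt$. By It\^o's formula,
\begin{equation}\label{ito}
\cL e^{-N\ip uh}=-Ne^{-N\ip uh}\big(\ip u{h''}+\ip{f(u)}{f(h)}\big).
\end{equation}
The mild form of (\ref{spde}) gives
\begin{equation}\label{mean}
P_tu_0\le\E u_t\le e^tP_tu_0 .
\end{equation}
By truncation, (\ref{mean}) justifies the test functions without compact support which appear below.

The right side of (\ref{ito}) is symmetric in $u$ and $h$. The resulting self-duality is due to Athreya and Swart \cite{AS} on a lattice; see also Horridge and Tribe \cite{HT}. We need the following extension.

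\begin{lemma}\label{dual}
Let $u^1,u^2,\tilde u$ be independent solutions with parameters $N_1$, $N_2$ and $N=N_1+N_2$. Suppose that their initial values are deterministic, that $u_0^1,u_0^2$ vanish near $+\infty$, and that $\tilde u_0$ vanishes near $-\infty$. Put $u=(N_1u^1+N_2u^2)/N$. Then $s\mapsto\E\exp(-N\ip{u_s}{\tilde u_{t-s}})$ is nondecreasing on $[0,t]$. It is constant if $u$ is instead a single solution with parameter $N$.
\end{lemma}

\begin{proof}
Replace $u_s$ by $P_\delta u_s$ and apply (\ref{ito}) to each solution. The terms with two derivatives cancel, so the derivative in $s$ is
\[
\E\Big[e^{-N\ip{P_\delta u_s}{\tilde u_{t-s}}}\Big(N\ip{f(P_\delta u_s)}{f(\tilde u_{t-s})}-\sum_iN_i\ip{f(u^i_s)}{f(P_\delta\tilde u_{t-s})}\Big)\Big].
\]
Integrate in $s$ and let $\delta\to0$, using (\ref{mean}) to control the spatial tails. The inner bracket tends to $\ip{Nf(u_s)-\sum_i N_if(u_s^i)}{f(\tilde u_{t-s})}$. This is nonnegative because $f$ is concave, and it is zero for a single solution.
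\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $\tilde u_0=1_{(x+y,\infty)}$. By Lemma \ref{dual}, $F_{t+s}(x+y)=\E\exp(-N\ip{u_t}{\tilde u_s})$. Since $\ip{u_t}{\tilde u_s}\le\int_x^\infty u_t+\int_{-\infty}^x\tilde u_s$, independence and reflection give
\[
F_{t+s}(x+y)\ge F_t(x)F_s(y).
\]
By Jensen's inequality and (\ref{mean}), $-\log F_t(vt)$ is locally bounded in $t$. Fekete's lemma shows that $I_\ep^-$ exists and is finite, and the same inequality gives convexity. Lemma \ref{dual} with $u_0^i=1_{(-\infty,0]}$ and $\tilde u_0=1_{(x,\infty)}$ says that $F_t^{N_1+N_2}(x)\le F_t^{N_1}(x)F_t^{N_2}(x)$, which is the superadditivity.

Next let $e_t(x)=\E u_t(x)$. By (\ref{shiga}) this is the probability that the system started from one particle at $x$ has a particle in $(-\infty,0]$ at time $t$, so $e_t$ is nonincreasing. From a configuration $(x_i)$ the corresponding probability is $1-\E\prod(1-u_t(x_i))\ge\max_ie_t(x_i)$. The Markov property therefore gives $e_{t+s}(x+y)\ge e_t(x)e_s(y)$. As before, $-t^{-1}\log e_t(vt)$ has a finite convex limit, which is then continuous in $v$. This limit is $I^+_\ep(v)$, because
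\[
(1-e^{-N})\,e_t(x+1)\le\PP(R_t>x)\le N\int_x^\infty e_t(y)dy
\]
and $e_t(vt)\le e^{(1-v^2/4)t}$ for $v\ge0$.
\end{proof}

\section{Large Deviations for Slow Fronts}

We bound $I_\ep^-$ above by $\mathcal A_v$ and below by $\mathcal B_v$, and then show that the bounds meet.

\begin{lemma}\label{up}
$I_\ep^-(v)\le N\mathcal A_v(U)$ for all $U\in\mathcal U$.
\end{lemma}

\begin{proof}
Let $h(x)=U(-x)$ and $z_t=N\ip{u_t(\cdot+vt)}h$. Writing $u$ for $u_t(\cdot+vt)$, we have
\[
\cL e^{-z}=-Ne^{-z}\int\big[u\,(h''-vh'+f(h))-u^2f(h)\big]dx\ge-N\mathcal A_v(U)e^{-z},
\]
where we maximized the integrand over $u$. Hence $\E e^{-z_t}\ge\exp(-z_0-N\mathcal A_v(U)t)$. It remains to note that $z_t\ge N\int_{vt}^\infty u_t-N\int_0^\infty(1-h)$.
\end{proof}

For the converse we would like to use the functional $\int dx\int_0^{u(x)}\varphi$. Its It\^o correction is infinite, so we smooth $u$ and add a gradient term which pays for the smoothing.

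\begin{lemma}\label{low}
$\liminf_{\ep\to0}N^{-1}I_\ep^-(v)\ge\mathcal B_v(\varphi)$ for all $\varphi\in\mathcal V$.
\end{lemma}

\begin{proof}
Put $\delta=N^{-1/2}$, $\rho(x)=(2\delta)^{-1}e^{-|x|/\delta}$ and $\bar u=\rho*u$, so that $\delta^2\bar u''=\bar u-u$. With $\kappa=\int_0^1\varphi$, define
\[
\Psi(u)=\int\Big(\int_0^{\bar u(x)}\varphi(y)dy-\kappa1_{x\le0}\Big)dx-\frac{\delta^3}2\int(\bar u')^2dx .
\]
This is finite at $u_t$, since $u_t-u_0$ is integrable by (\ref{mean}). The derivative of $\Psi$ is $\rho*q$, where $q=\varphi(\bar u)+\delta^3\bar u''$ and $|q-\varphi(\bar u)|\le\delta$. Its second derivative on the diagonal is
\[
r(y)=\int\varphi'(\bar u(x))\rho(x-y)^2dx-\delta^3\int(\rho')^2dx\ge-K/\delta .
\]
It\^o's formula gives $\cL e^{-N\Psi}=-N\mathcal D\,e^{-N\Psi}$, where
\[
\mathcal D=\int|\varphi'(\bar u)|(\bar u')^2+\frac1\delta\int(u-\bar u)^2+\ip{f(u)}{f(\rho*q)}+\frac1N\ip{f(u)}r .
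\]
The first two terms are $\ip q{\bar u''}$. To justify the formula, apply it to $\Psi(P_\eta u)$ and let $\eta\to0$. Only $\bar u$, $\bar u'$, $\bar u''$ and the $L^2$ norms of $\rho,\rho'$ occur, so every term converges.

Since $f$ is concave, $f(\rho*q)\ge\rho*f(q)$. For small $\delta$, the last two terms of $\mathcal D$ are therefore at least $\ip{\rho*f(u)}{g(\bar u)}$, where $g=f\circ\varphi-K\delta$ takes values in $[0,1]$. The function $f(\bar u)-\rho*f(u)$ is nonnegative, and its integral is
\[
\int\big(f(\bar u)-f(u)\big)=\int(u-\bar u)^2+\delta^2\int(1-2\bar u)\bar u''=\int(u-\bar u)^2+2\delta^2\int(\bar u')^2 .
\]
Consequently
\[
\mathcal D\ge\int\Big[\big(|\varphi'(\bar u)|-2\delta^2\big)(\bar u')^2+f(\bar u)g(\bar u)\Big]dx
\ge2\int_0^1\sqrt{(|\varphi'(y)|-2\delta^2)f(y)g(y)}\,dy .
\]
The last step uses $a^2+b^2\ge2ab$ and the fact that $\bar u$ goes from $1$ to $0$. The right side is deterministic and equals $\mathcal B_v(\varphi)+\kappa v-o(1)$. Hence
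\[
\E e^{-N\Psi(u_t)}\le K_\ep\exp\big(-Nt(\mathcal B_v(\varphi)+\kappa v-o(1))\big).
\]
Finally $\int_0^{\bar u}\varphi\le\min(\kappa,\bar u)$, so $\Psi(u)\le\kappa x+\int_x^\infty u+\delta$ for every $x$. Thus $F_t(vt)\le e^{N(\kappa vt+\delta)}\E e^{-N\Psi(u_t)}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{shoot}
If $|v|<2$, there is $U\in\mathcal U$ with $0<\mathcal A_v(U)\le\sup_{\mathcal V}\mathcal B_v$.
\end{lemma}

\begin{proof}
Consider the travelling wave form of the Hamilton equations for (\ref{action}), as in \cite{MeS}:
\begin{equation}\label{ham}
U''+vU'+f(U)(1-2\Phi)=0,\qquad\Phi''-v\Phi'+f(\Phi)(1-2U)=0 .
\end{equation}
For $s\in(0,1)$ start it from $U(0)=\Phi(0)=s$ and $-U'(0)=\Phi'(0)=f(s)$. By uniqueness $\Phi(x)=U(-x)$. Differentiation shows that $U'\Phi'+f(U)f(\Phi)$ is constant, so
\begin{equation}\label{first}
U'\Phi'=-f(U)f(\Phi).
\end{equation}
Hence $U'<0<\Phi'$ while $(U,\Phi)\in(0,1)^2$. For $x>0$ the solution can leave this square only through $U=0$ or $\Phi=1$. By uniqueness, $U'\neq0$ in the first case and $\Phi'\ne0$ in the second, and then (\ref{first}) shows that both cannot happen at once. The two corresponding sets of $s$ are thus open and disjoint.

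Both sets are nonempty. As $s\to0$, we have $\Phi=O(s)$ on bounded intervals, while $U/s$ tends to a solution of $y''+vy'+y=0$, which changes sign because $|v|<2$. As $s\to1$, we have $1-U=O(1-s)$, while $(1-\Phi)/(1-s)$ tends to a solution of $y''-vy'+y=0$.

Some $s$ therefore belongs to neither set. For this $s$, the solution converges monotonically as $x\to\infty$ to an equilibrium with $U<\Phi$. The only one is $(0,1)$. It is hyperbolic, so the convergence is exponential and $U\in\mathcal U$. By (\ref{ham}), $\mathcal A_v(U)=\int f(U)\Phi^2>0$. For $\varphi=\Phi\circ U^{-1}$, a change of variables and (\ref{first}) give
\[
\mathcal B_v(\varphi)=\int\big(-U'\Phi'+f(U)f(\Phi)+v\Phi U'\big)
=\int\big(\Phi(U''+vU')+f(U)f(\Phi)\big)=\int f(U)\Phi^2 .
\]
Modifying $\varphi$ on short intervals at $0$ and $1$ gives elements of $\mathcal V$ at an arbitrarily small loss in $\mathcal B_v$.
\end{proof}

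\begin{proof}[Proof of Theorem \ref{T2}]
By Lemmas \ref{up} and \ref{low}, it suffices to find $U\in\mathcal U$ with $\mathcal A_v(U)\le\sup\mathcal B_v$. Lemma \ref{shoot} does this for $|v|<2$. For $v\ge2$, the classical wave of speed $v$ has $\mathcal A_v=0$, and $\mathcal B_v(\eta\varphi)\to0$ as $\eta\to0$. The case $v\le-2$ and the symmetry of $I_0$ follow from
\[
\mathcal A_{-v}\big(1-U(-\,\cdot)\big)=\mathcal A_v(U)+v,\qquad
\mathcal B_{-v}\big(1-\varphi(1-\cdot)\big)=\mathcal B_v(\varphi)+v .
\]
For $v=0$ we may take $U=1-\Phi=(1+e^x)^{-1}$ in (\ref{ham}), which gives $I_0(0)=\int\Phi^2\Phi'=1/3$.
\end{proof}

\section{Large Deviations for Fast Fronts}

For $\theta>0$ put $\nu=\theta^2+1$ and
\[
m(t)=\E\int e^{\theta x}u_t\,dx,\qquad q(t)=\E\int e^{\theta x}u_t^2\,dx,\qquad g(t)=e^{-\nu t}m(t).
\]
Then $g'=-e^{-\nu t}q$. By the proof of Theorem \ref{T1} and Laplace's method, $t^{-1}\log m(t)$ converges to $\sup_v(\theta v-I_\ep^+(v))$. Call this limit $\nu-d(\theta)$, so that $d(\theta)\ge0$ is the decay rate of $g$. Since $I_\ep^+$ is convex and nondecreasing,
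\begin{equation}\label{leg}
I_\ep^+(v)=\frac{v^2}4-1+\sup_{\theta>0}\big(d(\theta)-(\theta-v/2)^2\big),
\end{equation}
and the function under the supremum is concave.

The next lemma follows one distinguished particle, as Derrida and Shi \cite{DS} do.

\begin{lemma}\label{dup}
If $0<p\le1$, then $d(\theta)\le KN^{-p}$, locally uniformly in $\theta>\sqrt{1+p}$.
\end{lemma}

\begin{proof}
Let $h\ge0$ be bounded with compact support, and let $\tilde u_0=\delta h$. By Lemma \ref{dual}, for $N\ge1$,
\[
\delta N\,\E\ip{u_t}h\ge\E\Big[1-\exp\Big(-N\int_{-\infty}^0\tilde u_t\Big)\Big]\ge\frac12\int_{-1}^0\E\tilde u_t(y)dy .
\]
Use (\ref{shiga}), divide by $\delta$, let $\delta\to0$, and then let $h\uparrow e^{\theta x}$. This gives $KN m(t)\ge\E\sum_ie^{\theta x_i(t)}$ for the system started from one particle at $0$.

Construct this system from a free branching Brownian motion. For each ordered pair $(i,j)$, mark $i$ at rate $N^{-1}\delta(x_i-x_j)dt$. A mark removes $i$ and its descendants if $j$ is still present. In particular, a particle with no mark on its ancestral line is present. The many-to-one formula \cite{CR} gives
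\[
\E\sum_ie^{\theta x_i(t)}\ge e^{\nu t}\,\E e^{-\ell_t/N}.
\]
On the right, a particle $\xi$ moves with generator $\partial_x^2+2\theta\partial_x$ and emits independent free systems at rate $2$, and $\ell_t$ is its total collision local time with them. Given $\xi$, a system emitted at time $s$ contributes on average at most
\[
Y_s=\int_0^\infty e^rp_r(\xi_{s+r}-\xi_s)\,dr .
\]
The exponential formula for Poisson processes and Jensen's inequality yield
\[
\E e^{-\ell_t/N}\ge\E\exp\Big(-2\int_0^t\min(1,Y_s/N)ds\Big)\ge\exp\big(-2tN^{-p}\,\E Y_0^p\big).
\]
With $\alpha=\theta/(1+p)$, we have $e^rp_r(x)\le r^{-1/2}e^{(1+\alpha^2)r-\alpha x}$. Split the integral defining $Y_0$ into unit intervals and condition on $\xi_n$ in the $n$-th. Then
\[
\E Y_0^p\le K\sum_{n\ge0}\E e^{p((1+\alpha^2)n-\alpha\xi_n)}=K\sum_{n\ge0}e^{pn(1-\theta^2/(1+p))}<\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{dlow}
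For $\theta>1$ and large $N$, $\ Kd(\theta)\ge\max\big\{N^{-1},\,N^{1-\theta^2}(\log N)^{-\theta^2-1}\big\}$.
\end{lemma}

\begin{proof}
We first show that a fixed share of $m(t)$ sits in clumps of mass at least of order $1/N$. Let $h(x)=e^{-x^2}$, $z_t(a)=N\ip{u_t}{h(\cdot-a)}$, $\psi(z)=z-1+e^{-z}$ and
\[
\Delta(t)=\int e^{\theta a}\,\E\psi(z_t(a))\,da .
\]
We have $h''\ge-2h$, $h\ge h^2$ and $z\psi'(z)\le2\psi(z)$. So It\^o's formula gives $\cL\psi(z)\ge-4\psi(z)+N\ip{f(u)}{h(\cdot-a)^2}$, whence
\[
\Delta'\ge-4\Delta+K^{-1}N(m-q).
\]
Fix $t$ and a small constant $\delta>0$, and suppose that $g(t+2)\ge(1-\delta)g(t)$. Then $\int_t^{t+1}(m-q)\ge m(t)/2$. As $m\ge q$ at all times, we obtain
\begin{equation}\label{clump}
Nm(s)\le K\Delta(s),\qquad t+1\le s\le t+2 .
\end{equation}
Since $\psi(z)\le z^2$, we have $\Delta\le KN^2q$, and (\ref{clump}) gives
\begin{equation}\label{loss1}
g(t+2)\le e^{-1/(KN)}g(t).
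\end{equation}
We also have $\psi(z)\le z\min(z,1)$ and $z_s(a)\le2N$. So for a large constant $j_0$, (\ref{clump}) implies
\begin{equation}\label{levels}
Nm(s)\le K\sum_{-j_0\le j\le\log2N}e^j\int e^{\theta a}\,\PP(z_s(a)\ge e^j)\,da .
\end{equation}

Now we let each clump grow until it saturates. Define $T=T_j$ by $(1-\theta^{-2})T=\log(Ne^{-j}\log N)$, so that $1\le T\le K\log N$, and put $y=a+2T/\theta$. Since $p_T(2T/\theta-x)\ge K^{-1}T^{-1/2}e^{-T/\theta^2}h(x)$, on the event $z_s(a)\ge e^j$ we have
\[
1\le e^TP_Tu_s(y)=\E_s\Big[u_{s+T}(y)+\int_0^Te^{T-r}P_{T-r}(u_{s+r}^2)(y)\,dr\Big].
\]
Use $u\le u^2+1/4$ in the first term, and integrate against $e^{\theta a}da$. This gives
\[
\int e^{\theta a}\,\PP(z_s(a)\ge e^j)\,da\le2e^{\nu s+(\theta^2-1)T}\big(|g'(s+T)|+g(s)-g(s+T)\big).
\]
Here $e^{(\theta^2-1)T}=(Ne^{-j}\log N)^{\theta^2}$. Substitute in (\ref{levels}) and integrate over $s\in[t+1,t+2]$. As $\sum_je^{j(1-\theta^2)}\le K$, we get
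\begin{equation}\label{loss2}
Ng(t)\le K(N\log N)^{\theta^2}\big(g(t)-g(t+K\log N)\big).
\end{equation}
If $g(t+2)<(1-\delta)g(t)$, then (\ref{loss1}) and (\ref{loss2}) are trivial. So both hold for every $t$, and iterating them proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For the lower bound, take $\theta=v/2$ in (\ref{leg}) and use Lemma \ref{dlow}. For the upper bound, let $0<p<\min(1,v^2/4-1)$. By Lemma \ref{dup}, $0\le d\le KN^{-p}$ on a fixed interval around $v/2$. By concavity, the supremum in (\ref{leg}) is attained in this interval for large $N$, so it is at most $KN^{-p}$.
\end{proof}

\section{Regularity of the Front}

This section shows that the front is close to a translate of $w$ with high probability, whatever its state was $2L^3$ time units earlier. Put $k=\pi/L$, $\mu=c/2=\sqrt{1-k^2}$ and $l=L/30$.

Our test function is the one-sided wave of speed $c$. This wave gives the survival probability of branching Brownian motion with absorption \cite{HHK}, and it serves as a comparison profile in \cite{MMQ}. The functional $Z$ below is a nonlinear version of the sine-weighted sum in \cite{BBS}, where the length $L$ also appears.

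Let $w_c$ solve $w_c''+cw_c'+f(w_c)=0$ with $w_c(-\infty)=1$. By the classical phase plane analysis, $w_c$ decreases until it reaches a first zero $x_0$. We normalize this decreasing part by $w_c(0)=w(0)$; then $w_c\to w$ in $C^1_{loc}$ as $L\to\infty$. Set $\Pi(x)=e^{\mu x}w_c(x)$, $\phi(x)=w_c(x_0-x)1_{x\ge0}$ and $\beta=\phi'(0+)$.

\begin{lemma}\label{wave}
We have $x_0=L+o(1)$ and $N\beta\tau\to1/A$. There are $A_c\to A$ and $z_c\to0$ such that
\begin{equation}\label{Pi}
\Pi(x)=A_ck^{-1}\sin k(x-z_c)+O(e^{-x/2}),\qquad0\le x\le x_0,
\end{equation}
and this relation may be differentiated. Moreover,
\begin{align}
&\phi'\ge f(\phi)/3&&\text{on }(0,\infty),\label{p1}\\
&0\le\phi'/\phi-\mu-k\cot kx\le K\phi&&\text{on }(0,L-1],\label{p2}\\
&N\phi(x)=(1+o(1))\,e^{\mu x}\sin(kx)/(A\tau k)&&\text{uniformly on }(0,L/2].\label{p3}
\end{align}
\end{lemma}

\begin{proof}
We have $\Pi''+k^2\Pi=w_c\Pi$. Beyond a fixed point $w_c\le1/25$, so $\Pi\le Ke^{x/5}$ there, and $w_c\Pi\le Ke^{-|x|/2}$ on $(-\infty,x_0]$. By variation of constants,
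\[
\Pi(x)=\int_{-\infty}^xk^{-1}\sin k(x-z)\,w_c(z)\Pi(z)\,dz .
\]
The same formula with $k=0$ shows that $\int e^zw^2=A$ and $\int ze^zw^2=0$. Define $A_ce^{-ikz_c}=\int_{-\infty}^{x_0}e^{-ikz}w_c\Pi\,dz$. Dominated convergence gives (\ref{Pi}). Since $x_0\to\infty$ and $\Pi>0$ before $x_0$, it follows that $x_0=L+o(1)$ and $\Pi'(x_0)\to-A$. Hence $\beta\sim Ae^{-L}$, and (\ref{L}) gives the limit of $N\beta\tau$.

Next, $\phi'(x)=\int_0^\infty e^{-cz}f(\phi(x+z))dz$. So $\phi'\le1-\phi$, which gives $f(\phi(x+z))\ge e^{-z}f(\phi(x))$ and hence (\ref{p1}).

Let $p=e^{-\mu x}\phi$ and $s=k^{-1}\sin kx$. Then $(p's-ps')'=\phi ps$, so $p/s$ increases from $\beta$. The quantity in (\ref{p2}) equals
\[
\frac1{p(x)s(x)}\int_0^x\phi ps\,dy\le\phi(x)\int_0^xe^{-\mu(x-y)}\Big(\frac{s(y)}{s(x)}\Big)^3dy,
\]
and $s(y)/s(x)\le1+2(x-y)$ for $y\le x\le L-1$. This proves (\ref{p2}). Integrating (\ref{p2}) gives (\ref{p3}), since $\phi(L/2)\le KLe^{-L/2}$.
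\end{proof}

Call a solution a \emph{front} if $u_0-1_{(-\infty,0]}$ is a.s.\ integrable, where $u_0$ may be random. By (\ref{mean}), a front remains a front when it is shifted in time and conditioned on an event of its past. The limits below hold along every family of fronts. They are therefore uniform over fronts, and they hold conditionally on the past with deterministic error bounds.

Put $U_t(x)=u_t(x+ct)$ and $\phi_a=\phi(\cdot-a)$, and define
\begin{gather*}
Z_t(a)=N\ip{U_t}{\phi_a},\qquad S_t(a)=N\ip{U_t}{\phi_a^2},\qquad Q_t(a)=N\ip{f(U_t)}{\phi_a^2},\\
B_t(a)=N\beta U_t(a)-N\ip{U_t^2}{f(\phi_a)} .
\end{gather*}
Since $\phi''-c\phi'+f(\phi)=\beta\delta_0$, the process $Z(a)$ has drift $B+Q$ and quadratic variation $2\int Q\,dt$. Hence
\begin{equation}\label{gen}
\cL e^{-\lambda Z}=-\lambda e^{-\lambda Z}\big(B+(1-\lambda)Q\big).
\end{equation}
The function $Z_t(\cdot)$ decreases from $\infty$ to $0$. Let $X_t$ be the unique root of $Z_t(a)=1$.

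For fixed $b\in\R$ and $\delta>0$ we have
\begin{equation}\label{shift}
|Z_t(a-b)-e^bZ_t(a)|\le\delta Z_t(a)+K_{b,\delta}\big(S_t(a)+\tau^{-1}\big).
\end{equation}
Indeed, by (\ref{p2}), $\phi'/\phi$ is close to $1$ on $[M,L-M]$ when $M$ is large. To the right of this interval $\phi\ge1/K_M$, and to the left $N\phi\le K_M/\tau$.

We now control the noise. Let $t\ge L^3$ and $s=t-L^3$. Choose an $\cF_s$-measurable $b$ with $\int_b^\infty u_s=L^5$. For $r\ge s$ put
\[
n_r(x)=\int_s^r\!\!\int e^{-(r-r')}p_{r-r'}(x-y)\sqrt{\ep f(u_{r'}(y))}\,W(dr'dy).
\]
Let $\eta=e^{-2L/5}$, and let $E_t$ be the event that $|n|\le\eta$ on $[s,t]\times[b,\infty)$ and $\int_{b+L^4}^\infty u_t\ge1$.

\begin{lemma}\label{noise}
For small $\ep$, $\ \PP(E_t^c\,|\,\cF_{t-L^3})\le e^{-L^4}$.
\end{lemma}

\begin{proof}
If $0\le h\le N$ vanishes near $-\infty$, the computation leading to (\ref{ito}) shows that $\exp(-\ip{u_r}{P_{t-r}h})$ is a supermartingale. So
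\begin{equation}\label{super}
\E_se^{-\ip{u_t}h}\le e^{-\ip{u_s}{P_{t-s}h}} .
\end{equation}
With $h=1_{[b+L^4,\infty)}$, the second requirement fails with probability at most $e^{1-L^5/3}$.

For the first, let $p=L^4$, and consider the grid of mesh $\delta=2^{-j}$ in $[s,s+\lceil L^3\rceil]\times[b,\infty)$. For neighbors $z,z'$, the squared $L^2$ distance between the kernels defining $n(z)$ and $n(z')$ is at most $K\delta^{1/2}$. The Burkholder-Davis-Gundy inequality, $f(u)\le u\le1$ and (\ref{mean}) give
\[
\E_s|n(z)-n(z')|^p\le(Kp\ep)^{p/2}\delta^{(p-2)/4}\big(\sigma(z)+\sigma(z')\big),
\]
where $\sigma(r,x)=e^{2L^3}P_{r-s}u_s(x)1_{r>s}$. By the choice of $b$, the sum of $\sigma$ over the grid is at most $\delta^{-2}e^{3L^3}$. The largest increment between neighbors thus has conditional $L^p$ norm at most $KL^2\sqrt\ep\,\delta^{1/5}$. Summing over $j$, with at most $\lceil L^3\rceil$ steps on the coarsest grid, bounds the norm of $\sup|n|$ by $KL^5\sqrt\ep\le e^{-2}\eta$. Markov's inequality completes the proof.
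\end{proof}

The next lemma is a Harnack inequality, and its proof is deterministic. We use the following standard interior estimate \cite{Lie}. If $\partial_ty=y''+g_1y+g_2$ on a rectangle and $|g_1|\le K$, then $|y|+|y'|\le K(\|y\|_{L^1}+\|g_2\|_\infty)$ away from the bottom and the sides.

\begin{lemma}\label{harnack}
On $E_t$, every $a$ with $Z=Z_t(a)\le L^4$ satisfies
\[
U_t(a+x)\le K(1+Z)(1+x)e^{-x}\quad(0\le x\le2l),\qquad U_t(a+x)\le e^{-l/2}\quad(x\ge2l).
\]
\end{lemma}

\begin{proof}
Since $N\phi(L)>L^4$, we have $a+ct+L>b+L^4$. So the bound on $n$ holds at $a+x+cr$ for all $r\in[s,t]$ and $x\ge-2L$. The function $u-n$ is a classical solution of the heat equation with the bounded source $f(u)+n$. Hence $U=U_r(a+x)$ is within $\eta$ of a $K$-Lipschitz function of $x\ge-L$ when $r\ge s+1$. Now $\int_{2l}^\infty U_t(a+x)dx\le Z/(N\phi(2l))\le KL^6e^{-2l}$, and the second assertion follows.

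Put $V(r,x)=e^{\mu x}\big(U_r(a+x)-n_r(a+x+cr)+\eta\big)\ge e^{\mu x}U$. Then
\begin{equation}\label{V}
\partial_rV=V''+(k^2-U)V+O(e^{-L/15}),\qquad-L\le x\le10l .
\end{equation}
Let $\omega=\pi/l=30k$, $T=20l/\omega^2$ and
\[
Y_r=\int_l^{10l}V(r,x)\sin\frac{\omega(x-l)}9\,dx .
\]
By (\ref{p3}), $Y_t\le KL^2(1+Z)$. If $Y_r\le e^{l/2}$, the Lipschitz property gives $U\le K(le^{-l/2})^{1/3}\le k^2$ on $[l,10l]$. In that case $Y_r'\ge-\omega^2Y_r/81-1$, because the boundary terms are nonnegative. A continuity argument backwards from $t$ yields
\begin{equation}\label{Y}
Y_r\le KL^2(1+Z)e^{\omega^2(t-r)/81}<e^{l/2},\qquad t-T-L^2\le r\le t .
\end{equation}
The interior estimate, on the spatial scale $L$, then gives $V(r,2l)\le KL(1+Z)e^{\omega^2(t-r)/81}$ for $r\ge t-T$.

Compare $V$ on $[t-T,t]\times[0,2l]$ with
\[
\bar V(r,x)=K(1+Z)\,e^{\omega^2(t-r)/10}\,\omega^{-1}\sin\frac{\omega(x+1)}3 .
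\]
We have $\partial_r\bar V-\bar V''-k^2\bar V=\omega^2\bar V/100$, so $\bar V$ is a supersolution of (\ref{V}). For large $K$ it dominates $V$ at $x=0$ and $x=2l$. It also does so at $r=t-T$, where $V\le2e^{2l}$. The maximum principle gives $V(t,x)\le K(1+Z)(1+x)$.
\end{proof}

We record some consequences, all valid on $E_t$. By (\ref{p3}) and $U^2\le U^{3/2}$,
\begin{equation}\label{c1}
\tau N\ip{U^2}{\phi_a}+\tau|B|\le K(1+Z)^{3/2},\qquad S-Q\le e^{-l/2}Z\qquad\text{if }Z\le L^4 .
\end{equation}
Since $|B|\le N\beta+Z$ always holds, we get the first of the following bounds. The second comes from Lemma \ref{harnack} at $a=X_t$.
\begin{equation}\label{c2}
\tau|B|\le K(1+Z)^2\ \text{ for all }a,\qquad\tau|B_t(X_t+y)|\le Ke^{-y/2}+L^{-2}\ \text{ for }y\ge0 .
\end{equation}
In particular, by Lemma \ref{noise},
\begin{equation}\label{c3}
\E\sup_a|\cL e^{-Z_t(a)}|\le K/\tau,\qquad t\ge L^3 .
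\end{equation}

\begin{lemma}\label{quiet}
For $t\ge L^3$, $\ \int_t^{t+L^3}\E\,Q_r(X_r+1)\,dr\le K$.
\end{lemma}

\begin{proof}
By (\ref{p1}) there is a constant $b$ such that $\phi(y-b)\le\phi(y)/(2e)$ for all $y\le L$. Let $D_r(a)=e^{-Z_r(a+b)}-e^{-Z_r(a)}\in[0,1]$, and note that $\int D_r(a)da=b$. Apply It\^o's formula to $D_r(a)^2$, take expectations and integrate in $a$. By (\ref{c3}),
\[
\int_t^{t+L^3}\!\E\int Nf(U_r(x))\int\Big(e^{-Z_r(a)}\phi(x-a)-e^{-Z_r(a+b)}\phi(x-a-b)\Big)^2da\,dx\,dr\le K .
\]
Restrict $a$ to the unit interval starting at $\max(X_r,x-L)$. There the expression being squared is at least $\phi(x-a)/(2e)\ge K^{-1}\phi(x-X_r-1)$.
\end{proof}

\begin{lemma}\label{equil}
For $t\ge2L^3$ there are events $\cG_t\subset E_t$ in $\cF_t$ with $\PP(\cG_t^c\,|\,\cF_{t-2L^3})\le o(1)$, on which
\[
U_t(X_t+y)=w(y)+o(1),\quad Z_t(X_t+y)=e^{-y}+o(1),\quad\tau B_t(X_t+y)=ye^{-y}+o(1).
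\]
The error bounds are deterministic, uniform in $t$ and locally uniform in $y$.
\end{lemma}

\begin{proof}
Random limits in this proof are in probability.

\emph{Step 1: $Z$ is almost constant near time $t$.} By Lemma \ref{quiet} there are deterministic times $t_1\in[t-2L^{5/2},t-L^{5/2}]$ and $t_2\in[t,t+L^{5/2}]$ with $Q_{t_i}(X_{t_i}+1)\to0$. By (\ref{c1}) and (\ref{shift}), $Z_{t_i}(X_{t_i}+y)\to e^{-y}$ for every $y$. By monotonicity,
\[
\sup_a\big|e^{-2Z_{t_i}(a)}-e^{-Z_{t_i}(a-\log2)}\big|\to0,\qquad i=1,2 .
\]
From now on let $a=X_{t_1}$. By (\ref{c3}), the mean of $e^{-Z_r(a+y-\log2)}$ changes by $o(1)$ between $t_1$ and $t_2$. Hence so does the mean of $e^{-2Z_r(a+y)}$. By It\^o's formula and (\ref{c3}), the expected quadratic variation of $e^{-Z_r(a+y)}$ on $[t_1,t_2]$ tends to $0$. With (\ref{c1}), this gives
\begin{equation}\label{const}
\sup_{t_1\le r\le t_2}|Z_r(a+y)-e^{-y}|\to0,\qquad\int_{t_1}^{t_2}S_r(a)\,dr\to0,\qquad X_t-a\to0 .
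\end{equation}

\emph{Step 2: the higher modes decay.} Let $g_j(x)=\sin(jkx)/\sin(kx)$ on $[0,L]$, extended as a constant for $x>L$. We have $g_j''+2k\cot(kx)g_j'=-(j^2-1)k^2g_j$ on $(0,L)$. So by (\ref{p2}), $\psi=\phi g_j$ satisfies
\[
\psi''-c\psi'+\psi=j\beta\delta_0-(j^2-1)k^2\psi+O(\phi^2).
\]
Thus $Z^j_r=N\ip{U_r}{\psi(\cdot-a)}$ obeys $dZ^j=-(j^2-1)k^2Z^jdr+d\mathcal E$ with $\mathcal E_{t_1}=0$. The drift and the quadratic variation rate of $\mathcal E$ are at most $K_j(\tau^{-1}+S+N\ip{U^2}{\phi_a})$. By (\ref{const}) and (\ref{c1}), $\sup_{[t_1,t]}|\mathcal E|\to0$. Solving the linear equation gives
\[
|Z_r^j|\le je^{-(j^2-1)k^2(r-t_1)}+2\sup|\mathcal E| .
\]
Fix $M$ and put $r_0=t-ML^2$. Then $Z^j_r\to1_{j=1}$ uniformly on $[r_0,t]$. The $g_j$ span the polynomials in $\cos kx$. Therefore the image of $NU_r(a+x)\phi(x)dx$ under $y=\min(x/L,1)$ converges weakly to $2\sin^2(\pi y)dy$, uniformly in $r\in[r_0,t]$.

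Let $V$ be as in (\ref{V}). By (\ref{p3}), $kV(r,Ly)\to A\sin\pi y$ weakly near $y=1/15$. By (\ref{Y}) and the interior estimate these functions are equi-Lipschitz there. Comparing with (\ref{Pi}), we get
\begin{equation}\label{bdry}
\sup_{r_0\le r\le t}L^{-1}|V(r,2l)-\Pi(2l)|\to0 .
\end{equation}

\emph{Step 3: the profile.} On $[r_0,t]\times[-L,2l]$, the difference $\Theta=V-\Pi$ solves
\[
\partial_r\Theta=\Theta''+(k^2-U-w_c)\Theta+O(e^{-L/15}).
\]
Fix $x_1\le0$ with $w(x_1)>1/2$. Define $h(x_1+x)=1+e^{x/2}$ for $x\le0$, and $h(x_1+x)=2\cos2kx+(4k)^{-1}\sin2kx$ for $x\ge0$. On $[-L,2l]$ this function is $C^1$ and comparable to $1+x_+$, and $h''+(k^2-w_c)h\le-k^2h$.

Lemma \ref{harnack} at time $r_0$ gives $|\Theta(r_0,\cdot)|\le Kh$ with probability tending to one, where $K$ does not depend on $M$. On the two sides $\Theta/h\to0$, by (\ref{bdry}) and $|\Theta(r,-L)|\le3e^{-\mu L}$. For each $\delta>0$, the maximum principle gives
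\[
|\Theta(r,x)|\le\big(\delta+Ke^{-k^2(r-r_0)}\big)h(x)
\]
with probability tending to one. As $\delta$ and $M$ are arbitrary, $U_t(X_t+y)\to w(y)$ locally uniformly.

Let $\cG_t$ be the part of $E_t$ on which the first two relations of the lemma hold with error $\delta_\ep$ for $|y|\le1/\delta_\ep$. If $\delta_\ep\to0$ slowly enough, uniformity over fronts gives the bound on its probability. On $\cG_t$, (\ref{p3}), Lemma \ref{harnack} and dominated convergence give
\[
A\tau B_t(X_t+y)=w(y)-\int_0^\infty xe^xw(x+y)^2dx+o(1).
\]
The function $\Sigma(x)=e^xw(x+y)$ satisfies $\Sigma''=e^xw(x+y)^2$. So the integral equals $w(y)+\lim_{x\to\infty}(x\Sigma'-\Sigma)=w(y)-Aye^{-y}$.
\end{proof}

\section{Large Deviations for the Critical Window}

Let $J^-(x)=\inf_{y\le x}J(y)$ and $J^+(x)=\inf_{y\ge x}J(y)$. These are the suprema of $\theta x-\Lambda(\theta)$ over $\theta\le0$ and over $0\le\theta<1$. In this section we prove that
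\begin{equation}\label{window}
\tau I_\ep^\pm(c+x/\tau)\to J^\pm(x).
\end{equation}
By convexity the convergence is then locally uniform. The function $\Lambda$ enters through Lemma \ref{equil} and the identities
\begin{equation}\label{gamma}
\int e^{\theta y}e^{-y}e^{-e^{-y}}dy=\Gamma(1-\theta),\qquad\theta\int e^{\theta y}ye^{-y}e^{-e^{-y}}dy=\Lambda(\theta)\Gamma(1-\theta).
\end{equation}

We first bound the probabilities from above. Take $u_0=1_{(-\infty,0]}$, let $E_t$ and $\cG_t$ be empty at times for which they were not defined, and put
\[
H_t=\int e^{\theta a}\big(1-e^{-Z_t(a)}\big)da\quad(0<\theta<1),\qquad H_t=\int e^{\theta a}e^{-Z_t(a)}da\quad(\theta<0).
\]
We may integrate (\ref{gen}) in $a$. For $\theta>0$ this follows from (\ref{mean}). For $\theta<0$ and $N>8|\theta|$ it follows from (\ref{super}), which gives $\E e^{-Z_t(a)/4}\le K_{t,\ep}e^{-N|a|/8}$ for $a<0$.

\begin{lemma}\label{lyap}
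Fix $\theta<1$, $\theta\ne0$, and $\delta\in(0,1)$. For small $\ep$ there is a process $\tilde H\ge H$, with $\tilde H_0$ finite and deterministic, such that
\[
\cL\tilde H_t\le\Big(\frac{\Lambda(\theta)+K\delta}\tau+\frac{K_\delta}\tau1_{\cG_t^c}+K_\delta1_{E_t^c}\Big)\tilde H_t .
\]
\end{lemma}

\begin{proof}
\emph{Case $\theta>0$.} Take $\tilde H=H$. We have $\cL H=\int e^{\theta a}e^{-Z}B\,da$ and $\tau B\le KU(a)$. Also $e^{\theta X}+\int_X^\infty e^{\theta a}Z\,da\le KH$. Integrating $N\phi(y)\int_{a+y}^{a+y+1}U\le Z(a)$ against $e^{\theta a}$ over $a\ge X$ gives
\[
\int_{X+y+1}^\infty e^{\theta x}U(x)\,dx\le\frac{Ke^{\theta y}}{N\phi(y)}H .
\]
With $y=1$ we see that $\cL H\le KH$ always. With $y=l$ the right side is $o(H)$. Together with Lemma \ref{harnack} at $X$, this shows that on $E_t$ we have $\tau\cL H\le KH$, and that the region $|a-X|>M$ contributes at most $\delta H$ when $M$ is large.

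On $\cG_t$, Lemma \ref{equil} and (\ref{gamma}) then give $\tau\cL H\le e^{\theta X}\Lambda(\theta)\Gamma(1-\theta)/\theta+2\delta H$ and $H\ge(1-o(1))e^{\theta X}\Gamma(1-\theta)/\theta$. Since $\Lambda(\theta)>0$, the claim follows.

\emph{Case $\theta<0$.} Here $H$ could be dominated by values of $a$ far behind the front, and we add a term which penalizes this. Write $[g]=\int e^{\theta a-Z(a)/2}g(a)da$, and take $\tilde H=H+\delta[1]$. Let $G=-Z'(a)$ and $\chi=8+\min(Z,L^4)$. Integration by parts in $a$ gives
\begin{equation}\label{parts}
[\chi^pG]\le4|\theta|\,[\chi^p],\qquad0\le p\le2 .
\end{equation}
By (\ref{p1}), $-3G\le B\le K/\tau$. So (\ref{gen}) and (\ref{parts}) give $\cL\tilde H\le K[1]\le K_\delta\tilde H$ always.

Now work on $E_t$. By (\ref{p1}), $3G+Q\ge N\ip{f(U)}{\phi_a}$. The right side is nonincreasing in $a$, and by (\ref{c1}) it is at least $Z/2-1$ when $Z\le L^4$. Hence $\chi\le K(1+G+Q)$ for all $a$. Multiplying by $\chi^{1/2}$ and using (\ref{parts}), we get $[\chi^{3/2}]\le K[\chi^{1/2}]+KL^2[Q]$. The part of $K[\chi^{1/2}]$ where $Z$ exceeds a large constant is absorbed by the left side, so
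\[
[1]\le[\chi^{3/2}]\le KH+KL^2[Q].
\]
We have $\tau|B|\le K(\chi^{3/2}+\chi G)$, by (\ref{c1}) when $Z\le L^4$ and by $\tau\le\chi$ otherwise. Thus (\ref{gen}) and (\ref{parts}) give $\tau\cL[1]\le K[\chi^{3/2}]-\tau[Q]/4$. Since $L^2=o(\tau)$,
\begin{equation}\label{pen}
\tau\cL[1]+(|\Lambda(\theta)|+1)[1]\le KH\quad\text{on }E_t .
\end{equation}
By (\ref{c2}), $\tau|\cL H|\le K[1]$ on $E_t$, so $\tau\cL\tilde H\le K_\delta\tilde H$ there.

On $\cG_t$, the parts of $H$ and $\tau\cL H$ with $|a-X|>M$ are small multiples of $[1]$ when $M$ is large. For $a>X+M$ this holds because $\theta<0$, and for $a<X-M$ because $Z\ge e^M/2$. Lemma \ref{equil} and (\ref{gamma}) give $\tau\cL H=\Lambda(\theta)H+o([1])$. Adding $\delta$ times (\ref{pen}) completes the proof.
\end{proof}

Let $C_t=\int_0^t(\tau^{-1}1_{\cG_r^c}+1_{E_r^c})dr$, and let $C^{(j)}$ be its increment over $[jL^3,(j+1)L^3]$. For fixed $q>0$ and $j\ge2$, Jensen's inequality in the time variable and Lemmas \ref{noise} and \ref{equil} give
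\[
\E_{(j-2)L^3}\,e^{qC^{(j)}}\le1+o(1)+e^{q(2\pi^2+L^3)-L^4}=1+o(1).
\]
Group the $j$ by their residue modulo $3$ and use H\"older's inequality. We get $\E e^{qC_t}\le K_{\ep,q}e^{o(1)t/\tau}$ for every fixed $q$. Hence, for any $q$ and $\delta$, and for $\ep$ small enough,
\[
\PP(K_\delta C_t>\delta t/\tau)\le K_\ep e^{-qt/\tau}.
\]

Let $v=c+x/\tau$. Given $u_t$, the probability of $R_t\le vt$ is at most $e^{-Z_t(xt/\tau)}$, and that of $R_t>vt$ is at most $K(1-e^{-Z_t(xt/\tau-L)})$. By monotonicity of $Z_t$, these are at most $K_\ep e^{-\theta xt/\tau}H_t$ for $\theta<0$ and $\theta>0$ respectively. By Lemma \ref{lyap},
\[
\tilde H_t\exp\big(-(\Lambda(\theta)+K\delta)t/\tau-K_\delta C_t\big)
\]
is a supermartingale. Splitting according to whether $K_\delta C_t\le\delta t/\tau$, and then letting $\delta\to0$, we obtain
\begin{equation}\label{wlow}
\liminf_{\ep\to0}\tau I_\ep^\pm(c+x/\tau)\ge J^\pm(x).
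\end{equation}

To bound the probabilities from below, we need the law of the motion over one block of time.

\begin{lemma}\label{block}
For fixed $s>0$ and $\theta\in\R$, uniformly over fronts and $t\ge2L^3$,
\[
\E\big|\E_te^{i\theta(X_{t+s\tau}-X_t)}-e^{s\Lambda(i\theta)}\big|\to0 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal S_r=E_r\cap\{S_r(X_r+1)\le1/L\}$. By Lemma \ref{quiet} and (\ref{c1}), $\int_t^{t+s\tau}\PP(\mathcal S_r^c)dr\le KL$. On $\mathcal S_r$, (\ref{shift}) gives $Z_r(X_r+1)\ge1/3$. By (\ref{p1}), $\phi(x+y)\ge e^{y/3}\phi(x)-e^{2y/3}\phi(x)^2$ for $y\ge0$. Hence $Z_r(X_r-y)\ge K^{-1}\min(e^{y/3},L)$, and (\ref{c2}) gives
\begin{equation}\label{tails}
\tau\big|\cL e^{-Z_r(a)}\big|\le Ke^{-|a-X_r|/2}+L^{-2}\quad\text{for all $a$, on }\mathcal S_r .
\end{equation}

Let $0\le g_0\le1$ be smooth with compact support and $g_0(0)=1$. Put $g(a)=e^{i\theta(a-X_t)}g_0((a-X_t)/L)$ and
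\[
Y_r=\int g(a)\,d_ae^{-Z_r(a)},\qquad\text{so that}\qquad|Y_r|\le1,\quad\cL Y_r=\int g'(a)e^{-Z_r(a)}B_r(a)\,da .
\]
By Lemma \ref{equil} and (\ref{gamma}), $Y_r=\Gamma(1-i\theta)g(X_r)+o(1)$ on $\cG_r$. Using (\ref{tails}) as well, $\tau\cL Y_r=\Lambda(i\theta)Y_r+o(1)$ on $\cG_r\cap\mathcal S_r$. Moreover $\tau|\cL Y_r|$ is at most $K$ on $\mathcal S_r$, at most $KL$ on $E_r$, and at most $KL\tau$ always. Therefore
\[
\E\int_t^{t+s\tau}|\cL Y_r-\tau^{-1}\Lambda(i\theta)Y_r|\,dr\to0 .
\]
Solving the linear equation gives $\E_tY_{t+s\tau}-e^{s\Lambda(i\theta)}Y_t\to0$ in $L^1$. As $\Gamma(1-i\theta)\ne0$, it follows that $\E_tg(X_{t+s\tau})\to e^{s\Lambda(i\theta)}$. The case $\theta=0$ shows that the factor $g_0$ may be removed.
\end{proof}

Let $\xi$ be the L\'evy process with exponent (\ref{Lambda}). Fix $s\ge4\pi^2$, let $O$ be $(-\infty,xs)$ or $(xs,\infty)$, and let $0<p<\PP(\xi_s\in O)$. Put $t_n=ns\tau$ and
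\[
\Omega_n=\big\{\PP(X_{t_{n+1}}-X_{t_n}\in O\,|\,\cF_{t_n})\ge p\big\}.
\]
Lemma \ref{block} and the continuity theorem give $\PP(\Omega_n^c\,|\,\cF_{t_{n-1}})\le o(1)$, uniformly in $n\ge1$. So on $\Omega_n$, the conditional probability that the next increment lies in $O$ and that $\Omega_{n+1}$ occurs is at least $p-o(1)$. Thus, with probability at least $\frac12(p-o(1))^n$, we have $|X_{t_1}|\le K_\ep$ and the next $n$ increments lie in $O$.

Since $Z_t(X_t)=1$, each of the events $R_t>ct+X_t$ and $R_t\le ct+X_t+L$ has probability at least $1/K$ given the solution. As $I_\ep^\pm$ are continuous, bounded shifts do not affect the rates. Hence $\limsup\tau I_\ep^\pm(c+x/\tau)\le-s^{-1}\log p$, with the sign given by the choice of $O$. Let $p\uparrow\PP(\xi_s\in O)$ and then $s\to\infty$. By Cram\'er's theorem \cite{DZ}, the right side tends to $J^\pm(x)$. Together with (\ref{wlow}), this proves (\ref{window}).

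\section{Large Deviations for All Velocities}

One more estimate on the deterministic problem is needed to join the regimes.

\begin{lemma}\label{test}
As $L\to\infty$, $\ I_0\big(2\sqrt{1-\pi^2/L^2}\,\big)\le(1+o(1))A^2e^{-L-1}$.
\end{lemma}

\begin{proof}
Let $h(y)=e^{1-2y}|w'(1-y)|$. Differentiating the equation for $w$ gives $h''+2h'+h=2w(1-y)h$. The function $\Sigma(z)=e^zw(z)$ satisfies $\Sigma''=e^zw^2$, so $\Sigma(z)=Az+O(z^2e^{-z})$ as $z\to\infty$. Hence $h(y)=-Aye^{-y}+O(y^2)$ as $y\to-\infty$, and this may be differentiated twice. By Lemma \ref{wave}, $e^Lw_c(x_0+y)\to-Aye^{-y}$ in $C^2_{loc}(-\infty,0]$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Define $U\in\mathcal U$ by
\[
U(x_0+y)=\chi(y+M)\,w_c(x_0+y)+\big(1-\chi(y+M)\big)e^{-L}h(y).
\]
Let $L\to\infty$ in $e^L\mathcal A_c(U)$. The region $y<-M-1$ contributes nothing, and $[-M-1,-M]$ contributes $O(M^3e^{-M})$. By dominated convergence, $y>-M$ contributes at most
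\[
\int w(1-y)^2h(y)\,dy=e^{-1}D,\qquad D=\int e^{2z}w^2|w'|\,dz .
\]
Integration by parts gives $D=\frac23\int\Sigma\Sigma''$. On the other hand $D=\int\Sigma''(\Sigma-\Sigma')=\int\Sigma\Sigma''-A^2/2$. So $D=A^2$, and we let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The middle line is (\ref{window}). For the other two we may assume that $v\to v_0$. If $v_0\ne2$, they follow from Theorems \ref{T2} and \ref{T3}, since convex functions which converge pointwise converge locally uniformly. So let $v_0=2$.

For $v<2$, write $v=2\sqrt{1-\pi^2/L_v^2}$. Then $L_v=\pi/\sqrt{2-v}+o(1)$ as $v\uparrow2$. Fix $M>0$, and let $\ep_1,N_1,\tau_1,c_1$ be the parameters which correspond in (\ref{L}) to the length $L_v+M$. Then $\tau_1(v-c_1)\to-M$, so (\ref{window}) gives
\begin{equation}\label{match}
N_1^{-1}I_{\ep_1}^-(v)=\big(e^{-M}J(-M)+o(1)\big)A^2e^{-L_v}.
\end{equation}
Choosing $\theta=-e^{M-1}$ in the definition of $J$ shows that $\liminf_{M\to\infty}e^{-M}J(-M)\ge e^{-1}$. By Theorem \ref{T2}, the left side of (\ref{match}) is at most $I_0(v)$. With Lemma \ref{test} we conclude that $I_0(v)\sim A^2e^{-L_v-1}$, which is the last assertion of the theorem.

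Suppose that $\tau(v-c)\to-\infty$. Then $L-L_v\to\infty$, so $N/N_1\to\infty$. Superadditivity and Theorem \ref{T2} give
\[
\lfloor N/N_1\rfloor\,I^-_{\ep_1}(v)\le I_\ep^-(v)\le NI_0(v).
\]
By (\ref{match}), the ratio of the outer terms tends to $1$ as $\ep\to0$ and then $M\to\infty$. This proves the first line.

Suppose finally that $\tau(v-c)\to+\infty$. Since $v\to2$, we must show that $I_\ep^+(v)\sim v-c$. By (\ref{window}), $I_\ep^+(c)=o(1/\tau)$. By convexity, the slope of $I_\ep^+$ over $[c,v]$ lies between its slopes over $[c,c+M/\tau]$ and over $[c,2+\delta]$. These tend to $J^+(M)/M$ by (\ref{window}) and to $1+\delta/4$ by Theorem \ref{T3}. Both tend to $1$ as $M\to\infty$ and $\delta\to0$, which completes the proof.
\end{proof}

\end{document}
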